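\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cQ}{\mathcal{Q}}
\renewcommand{\Im}{{\rm Im}\,}
\renewcommand{\Re}{{\rm Re}\,}
\DeclareMathOperator{\Tr}{Tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{Vertex models, TASEP and geodesics in the lower tail}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the scaling limit of the geodesic in exponential last passage
percolation conditioned on a lower tail large deviation. The conditioned model
is the totally asymmetric simple exclusion process (TASEP) forced to carry an
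atypically large current. It is also a continuous limit of the five vertex model
with boxed plane partition boundary conditions. The geodesic was known not to
concentrate around any deterministic curve. We prove that it converges to a level
curve of an explicit function, taken at a uniformly distributed level. The
one-point distribution is obtained from a Cauchy identity with two cutoffs, which
turns the problem into one about a random projection. The law of the whole curve
follows by showing that almost optimal paths do not merge. In particular,
the midpoint of the geodesic has an elementary limiting density.
\end{abstract}

\section{Introduction}
The Cauchy identity
\begin{align}
\sum_\lambda s_\lambda(z)s_\lambda(y)=\prod_{j,k}\frac{1}{1-z_jy_k}
\end{align}
links symmetric polynomials to interacting particle systems. Cutting the sum off
at $\lambda_1\le T$ gives the distribution of a last passage time, and hence of
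the current of the TASEP \cite{Jo}. Motegi and Sakai \cite{MS} derived a Cauchy
identity with a cutoff for Grothendieck polynomials from the five vertex model.
They proposed applications to boxed plane partitions and to the TASEP with an
atypical current. The thermodynamics of the five vertex model has since been
studied in \cite{GKW,BP}.

These two subjects meet in the lower tail of last passage percolation. Put
independent exponential weights of mean one on an $n\times n$ square, and let $G$
be the largest weight of an up-right path joining opposite corners. The maximizing
path is called the geodesic. Typically $G\approx4n$, and the geodesic stays near
the diagonal. We condition on
\begin{align}
G\le 4\kappa n,\qquad 0<\kappa<1,\label{event}
\end{align}
an event whose probability is exponentially small in $n^2$.

The behavior of the geodesic in the lower tail was left open by Deuschel and
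Zeitouni \cite{DZ}, who showed for the Poissonian model that it stays near the
diagonal in the upper tail. Basu, Ganguly and Sly \cite{BGS} proved that under
\eqref{event} it does not concentrate around any deterministic curve. To our
knowledge, neither the existence nor the form of a limit was known. Much more is
available in neighboring regimes. Liu \cite{Liu} gave a formula for the one-point
distribution of the geodesic and found its limit for typical values of $G$. In the
upper tail of the directed landscape the limit is a Brownian bridge \cite{GHZ}.
The degenerate case $\kappa=0$ corresponds to a uniformly random square Young
tableau, for which Ma\'slanka and \'Sniady \cite{MaS} proved that the sliding path
converges to a random member of a one-parameter family of curves.

In this paper, we solve the problem for every $\kappa\in(0,1)$. We construct an
explicit function $F$ on the unit square and prove that the rescaled geodesic
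converges in law to the curve
\begin{align}
F(x,y)=U,\qquad U\text{ uniform on }(0,1).
\end{align}
Thus a single uniform variable carries all the macroscopic randomness. At the
midpoint $x+y=1$, the displacement $u=x-y$ has the limiting density
\begin{align}
\frac{2\kappa}{\pi(1-\kappa)^2}\,(\eta-\arctan\eta),\qquad
\eta=\frac{\sqrt{1-\kappa^2-u^2}}{\kappa},\qquad u^2<1-\kappa^2 .
\label{midpoint}
\end{align}

The proof has two parts. We first cut the square along a column, apply the RSK
correspondence to both halves and glue the two interlacing arrays into one. This
gives an exact formula for the position of the geodesic in terms of a random
projection, which we analyze by a loop equation. The gluing is reminiscent of the
tacnode ensembles \cite{Jo2}, and of the realization of Grothendieck measures as
cross-sections of Schur processes \cite{GP}. We then consider the paths whose
weights are within $O(1/n)$ of the maximum. We show that they keep their order, so
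that the rank of the geodesic among them is conserved. Locating one path by its
rank among many is also the idea behind \cite{MaS}, where the tools are
representation theoretical. Our tools are log-concavity and the coalescence
argument of Licea and Newman \cite{LN}.

The plan of the paper is the following. Section 2 introduces the model and states
the main theorem. Section 3 contains the Cauchy identity and the exact formula.
In section 4, we show that the geodesic visits a bulk site with probability
$O(1/n)$. The function $F$ is computed in section 5, and the convergence of the
whole path is proved in section 6. We conclude in section 7.

\section{Five vertex model and conditioned TASEP}
Let $\omega_v$, $v\in\{1,\dots,n\}^2$, be independent exponential variables of
mean one. The site $(i,j)$ lies in column $i$ and row $j$. The last passage times
are defined by
\begin{align}
G(i,j)=\omega_{(i,j)}+\max\{G(i-1,j),G(i,j-1)\},\qquad G(0,j)=G(i,0)=0 .
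\label{LPP}
\end{align}
We write $G=G(n,n)$ and $|\omega|=\sum_v\omega_v$, and denote the geodesic from
$(1,1)$ to $(n,n)$ by $\Gamma$. In the TASEP with step initial condition, $G(i,j)$
is the time of the $i$th jump of the $j$th particle.

If the $\omega_v$ are nonnegative integers with weight $q^{|\omega|}$, a table
\eqref{LPP} with $G\le T$ is a boxed plane partition. The site $v$ is an addable
corner of exactly $\omega_v$ of the Young diagrams $\{w:G(w)\le k\}$, $0\le k<T$.
So each such corner has weight $q$, and we obtain a five vertex model
(cf.\ \cite{GKW,Ye}). The exponential model is its limit $q\to1$.

Throughout, $T=T_n$ is any sequence with $T/4n\to\kappa\in(0,1)$. Set
\begin{align}
Z(T)=\mathrm{Prob}(G\le T),\qquad \Lambda=Z'(T)/Z(T).
\end{align}
Let $\PP$ be the law of $\omega$ given $G\le T$, with expectation $\EE$. Let $\QQ$
be its law given $G=T$, that is, the normalized surface measure on $\{G=T\}$ with
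density $e^{-|\omega|}$. Since $G$ is convex in $\omega$, the measure $\PP$ is
log-concave. Both measures are invariant under transposition and under rotation of
the square by $\pi$. We put $\square_\delta=[\delta n,(1-\delta)n]^2$. Constants
$C,c$ may depend on $\kappa$ and on fixed parameters such as $\delta$, but not on
$n$.

To describe the limit, take $0<x<y<1$ and consider the quartic polynomial
\begin{align}
\cQ_t(z)=\left\{\kappa t(z^2-1)+(x-y)z+x+y-1\right\}^2
-z^2(1-\kappa^2+\kappa^2z^2).\label{quartic}
\end{align}
For $-1<t<1$ we have $\cQ_t(\pm1)<0\le\cQ_t(0)$, so there are at least two roots
in $(-1,1)$, counted with multiplicity. Hence there is at most one root $\zeta(t)$
in the upper half-plane. We put $\zeta(t)=0$ when there is none. Define $t_*$ and
$F$ by
\begin{align}
\frac{\kappa}{\pi}\int_{-1}^{t_*}\Im\zeta(t)\,dt=x,\qquad
F(x,y)=\frac{\kappa^2}{\pi(1-\kappa)^2}\int_{-1}^{t_*}
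\Im\!\left[(\zeta(t)-1)^2\right]dt.\label{defF}
\end{align}
The proof shows that $t_*$ exists, and $F$ clearly does not depend on its choice.
We extend $F$ to the open unit square by $F(y,x)=1-F(x,y)$.

\begin{theorem}\label{main}
The function $F$ is locally Lipschitz. On each line $x+y=s$, $0<s<2$, it increases
weakly with $x$ from $0$ to $1$. For $0<\alpha<1$, let $\gamma_\alpha(s)$ be the
leftmost point of this line at which $F=\alpha$. Under $\PP$, the path $\Gamma/n$,
parametrized by $x+y$, converges in law in the uniform topology to $\gamma_U$,
where $U$ is uniform on $(0,1)$.
\end{theorem}

We end this section with a relation between $\PP$ and $\QQ$. Let $\Gamma_v$ be the
heaviest path from $(1,1)$ to $(n,n)$ through $v$, and let $T-S_v$ be its weight.
Put
\begin{align}
B_v=S_v+\omega_v,\qquad p_v=\frac{1}{e^{B_v}-1}.
\end{align}

\begin{lemma}\label{palm}
Let $D$ be an antidiagonal $\{i+j=\mathrm{const}\}$, and let $\mathcal F_D$ be
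generated by the weights outside $D$. For $v\in D$, both $B_v$ and $\Gamma_v$ are
$\mathcal F_D$-measurable. Under $\PP$ and given $\mathcal F_D$, the $\omega_v$,
$v\in D$, are independent with densities $(1+p_v)e^{-\omega}$ on $[0,B_v]$.
Moreover,
\begin{align}
&\PP(S_v\le\epsilon\mid\mathcal F_D)=\min\{1,(e^\epsilon-1)p_v\},\label{slack}\\
&\Lambda\,\QQ(v\in\Gamma,\ \Gamma\in A)=\EE[p_v\one(\Gamma_v\in A)]
\quad\text{for every set $A$ of paths}.\label{palmeq}
\end{align}
\end{lemma}
\begin{proof}
Each path meets $D$ exactly once. Hence $G\le T$ means that $\omega_v\le B_v$ for
all $v\in D$, which gives all the assertions up to \eqref{slack}. The part of
$\{G=T\}$ on which $v\in\Gamma$ is the graph $\omega_v=B_v$, and the conditional
density of $\omega_v$ at $B_v$ is $p_v$. This gives \eqref{palmeq}.
\end{proof}

\section{Cauchy identity and random projections}
Write $\tilde\lambda\prec\lambda$ for
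$\lambda_1\ge\tilde\lambda_1\ge\lambda_2\ge\tilde\lambda_2\ge\cdots$.
The RSK correspondence \cite{St} is a bijection from nonnegative integer arrays
with $i$ columns and $n$ rows to pairs consisting of a chain
$\emptyset=\lambda^{(0)}\prec\dots\prec\lambda^{(n)}$ and a semistandard tableau
of shape $\lambda^{(n)}$ in $i$ letters. Here $\lambda^{(j)}$ is the shape of the
first $j$ rows. It has at most $\min(i,j)$ parts, its size is the sum of the
entries in these rows, and $\lambda_1^{(j)}=G(i,j)$. By Greene's theorem, the
shapes are continuous, homogeneous and piecewise linear in the entries. They are
therefore defined for real arrays too.

Fix $1\le i,j\le n-1$. The first $i$ columns of $\omega$ give the chain
$\lambda^{(k)}$. The other columns, rotated by $\pi$, give a chain
$\emptyset=\mu^{(n)}\prec\dots\prec\mu^{(0)}$, in which $\mu_1^{(k)}$ is the last
passage time from $(i+1,k+1)$ to $(n,n)$. We abbreviate $\lambda=\lambda^{(j)}$,
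$\mu=\mu^{(j)}$, and pad partitions with zeros. Let $G^-$ (resp.\ $G^+$) be the
largest weight of a path that leaves column $i$ in a row $\le j$ (resp.\ $>j$).
Our aim is to compute
\begin{align}
F_{ij}=\QQ(G^+>G^-),
\end{align}
the probability that $\Gamma$ passes above the point $(i+\frac12,j+\frac12)$.
For two cutoffs $T_\pm$, set
\begin{align}
\nu&=(T_--\mu_{n-i},\dots,T_--\mu_1,\lambda_1,\dots,\lambda_j),\nonumber\\
\nu'&=(T_+-\lambda_i,\dots,T_+-\lambda_1,\mu_1,\dots,\mu_{n-j}).\label{nu}
\end{align}

\begin{theorem}\label{cauchy}
For nonnegative integer arrays and integers $T_\pm\ge0$, we have
\begin{align}
\sum_{G^-\le T_-,\ G^+\le T_+}q^{|\omega|}
=q^{(n-i)T_-+iT_+}\sum_{\lambda,\mu}
s_\nu\big((q^{-1})^{n-i},1^j\big)\,s_{\nu'}\big((q^{-1})^{i},1^{n-j}\big),
\end{align}
where exponents in the arguments denote repetition. The sum is over $\lambda$ and
$\mu$ with at most $\min(i,j)$ and $\min(n-i,n-j)$ parts and with
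$\lambda_1+\mu_1\le\min T_\pm$. Each term is the contribution of the arrays with
shapes $\lambda,\mu$.
\end{theorem}
\begin{proof}
After summing over the tableaux, the two chains have the weight
$s_{\lambda^{(n)}}(q,\dots,q)\,s_{\mu^{(0)}}(q,\dots,q)$, with $i$ and $n-i$
variables. The heaviest path leaving column $i$ in row $k$ has weight
$\lambda_1^{(k)}+\mu_1^{(k-1)}$. Thus, once $\lambda$ and $\mu$ are fixed, the sum
factorizes into the levels $k<j$ and the levels $k>j$.

For $k\le j$, build $\nu^{(k)}$, of length $n-i+k$, from $\lambda^{(k)}$ and
$\mu^{(k)}$ as in the first line of \eqref{nu}. The relation
$\nu^{(k-1)}\prec\nu^{(k)}$ is equivalent to the three conditions
\begin{align*}
\mu^{(k)}\prec\mu^{(k-1)},\qquad
\lambda_1^{(k)}+\mu_1^{(k-1)}\le T_-,\qquad
\lambda^{(k-1)}\prec\lambda^{(k)}.
\end{align*}
Also $s_{\mu^{(0)}}(q,\dots,q)=q^{(n-i)T_-}s_{\nu^{(0)}}(q^{-1},\dots,q^{-1})$.
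By the branching rule, the levels $k<j$ sum to
$q^{(n-i)T_-}s_\nu((q^{-1})^{n-i},1^j)$. Rotation by $\pi$ gives the other factor.
\end{proof}

We now pass to exponential weights. For $\nu\in\mathbb R^r$ and $h\le r$, define
\begin{align}
\cI_h(\nu)=\int e^{\sum_a\nu_a\Pi_{aa}}\,d\Pi,\qquad
m_a(\nu)=\frac{\partial\log\cI_h}{\partial\nu_a},\qquad
O_h(\nu)=\sum_{a>h}m_a(\nu),
\end{align}
where $d\Pi$ is the uniform measure on orthogonal projections of rank $h$ in
$\mathbb C^r$. The function $\cI_h$ is symmetric, $0\le m_a\le1$, and
$\sum_am_a=h$. The formulae of Weyl and Harish-Chandra give
\begin{align}
\lim_{\epsilon\to0}
\frac{s_{\lfloor\nu/\epsilon\rfloor}(e^{\epsilon\beta_1},\dots,e^{\epsilon\beta_r})}
{s_{\lfloor\nu/\epsilon\rfloor}(1^r)}
=\int_{U(r)}e^{\Tr(W\mathrm{diag}(\nu)W^*\mathrm{diag}(\beta))}\,dW,\label{HC}
\end{align}
locally uniformly for $\nu_1\ge\dots\ge\nu_r\ge0$ and $\beta\in\mathbb C^r$.
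Put $q=e^{-\epsilon}$ in Theorem~\ref{cauchy}, divide the cutoffs by $\epsilon$,
and let $\epsilon\to0$. By \eqref{HC} and the Weyl dimension formula,
\begin{align}
\mathrm{Prob}(G^-\le T_-,G^+\le T_+)=c_{nij}\,e^{-(n-i)T_--iT_+}
\int\Delta^*(\nu)\Delta^*(\nu')\,\cI_{n-i}(\nu)\,\cI_i(\nu')\,d\lambda\,d\mu.
\label{twocut}
\end{align}
Here $\Delta^*$ is the Vandermonde product with the identically vanishing factors
omitted, and $c_{nij}$ does not depend on $T_\pm$.

From now on $\nu,\nu'$ are taken at $T_\pm=T$. Put $d=|j-i|$. We call the nonzero
$\lambda_l$, together with the numbers $T-\mu_k$ for nonzero $\mu_k$, the
\emph{free points} $\xi_1<\dots<\xi_{n-d}$. Their density under $\PP$ is
proportional to the integrand of \eqref{twocut}, that is, to
\begin{align}
\prod_{k<l}(\xi_l-\xi_k)^2\prod_l\xi_l^d(T-\xi_l)^d\ \cI_{n-i}(\nu)\,\cI_i(\nu').
\label{density}
\end{align}

This density comes from a single matrix model for all $(i,j)$. Let
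$\Sigma=\mathrm{diag}(\sigma_a)$ be the $2n\times2n$ matrix with $n$ diagonal
entries $+1$ and $n$ entries $-1$, and put $P_\pm=(1\pm\Sigma)/2$. Let $\Pi$ be a
random projection of rank $n$ in $\mathbb C^{2n}$ with law proportional to
\begin{align}
e^{T\Tr\Pi P_+}\,d\Pi.\label{model}
\end{align}
Let $E$ be a set of $n-i$ coordinates with $\sigma_a=1$ and $j$ coordinates with
$\sigma_a=-1$, and let $E'$ be its complement.

\begin{proposition}\label{matrix}
The spectra of the principal submatrices of $T\Pi$ on $E$ and $E'$ have the law of
$(\nu,\nu')$ under $\PP$. Given the spectra, $m_a(\nu)$ is the expectation of
$\langle\psi,P_+\psi\rangle$, where $\psi$ is a unit eigenvector for a simple
eigenvalue $\nu_a$. The same holds for $\nu'$.
\end{proposition}
\begin{proof}
Under $d\Pi$, the submatrix of size $n-d$ has the Jacobi eigenvalue density
proportional to $\prod(\xi_l-\xi_k)^2\prod\xi_l^d(T-\xi_l)^d$ \cite{Co}. The other
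submatrix has the eigenvalues $T-\xi_l$, together with $0$ and $T$ of multiplicity
$d$ each. Given the spectra, the two submatrices are independent and unitarily
invariant. The weight in \eqref{model} factorizes over them, and its two factors
average to $\cI_{n-i}(\nu)$ and $\cI_i(\nu')$. Differentiating these averages gives
the second assertion.
\end{proof}

\begin{theorem}\label{exact}
Put
\begin{align*}
V=\sum_{k=1}^{n-i}\sum_{l=1}^{j}\frac1{T-\mu_k-\lambda_l},\qquad
V'=\sum_{k=1}^{n-j}\sum_{l=1}^{i}\frac1{T-\mu_k-\lambda_l}.
\end{align*}
Then
\begin{align}
\Lambda(1-F_{ij})=\EE[V-O_{n-i}(\nu)],\qquad
\Lambda F_{ij}=\EE[V'-O_i(\nu')].\label{exact1}
\end{align}
If $j>i$, let $M_l$ be the value of $m_a(\nu)$ at the entry $\lambda_l$, and $M'_l$
the value of $m_a(\nu')$ at the entry $T-\lambda_l$. Then
\begin{align}
\Lambda F_{ij}=\frac12\,\EE\sum_{l=1}^i
\left(\frac d{\lambda_l}-\frac d{T-\lambda_l}+M_l+M_l'-2\right).\label{exact2}
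\end{align}
\end{theorem}
\begin{proof}
At $T_\pm=T$, the logarithmic derivatives of the left side of \eqref{twocut} in
$T_-$ and $T_+$ are $\Lambda(1-F_{ij})$ and $\Lambda F_{ij}$. The integrand on the
right vanishes on the moving boundary, so we may differentiate under the integral.
Increasing $T_-$ shifts the first $n-i$ entries of $\nu$. The Vandermonde product
contributes $V$, and the remaining factors contribute
$\sum_{a\le n-i}m_a(\nu)-(n-i)=-O_{n-i}(\nu)$. The derivative in $T_+$ is computed
in the same way, which proves \eqref{exact1}.

For $j>i$, integrating \eqref{density} by parts along
$\sum_{l\le i}\partial/\partial\lambda_l$ gives
\begin{align*}
2\,\EE V'=\EE\sum_{l\le i}\left(\frac d{\lambda_l}-\frac d{T-\lambda_l}+M_l-M'_l\right).
\end{align*}
Since $O_i(\nu')=i-\sum_lM'_l$, we obtain \eqref{exact2}.
\end{proof}

The normalization is determined by the Laguerre ensemble with a wall, whose limit
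is known \cite{Jo,VMB}.

\begin{lemma}\label{norm}
Write the eigenvalues of $\Pi$ compressed to the range of $P_-$ as
$(1-\cos\phi_k)/2$, $0\le\phi_k\le\pi$. The empirical measure of the $\phi_k$
converges in probability to $(1+\kappa\cos\phi)\,d\phi/\pi$, and
\begin{align}
\frac1n\,\EE\sum_k\cos\phi_k\to\frac\kappa2,\qquad
\frac\Lambda n\to\frac{(1-\kappa)^2}{4\kappa}.\label{Lambda}
\end{align}
\end{lemma}
\begin{proof}
The variables $c_k=\cos\phi_k$ have density proportional to
$\prod(c_k-c_l)^2e^{T\sum c_k/2}$ on $[-1,1]^n$. Their empirical measure converges
to the equilibrium measure in the field $2\kappa c$ \cite{HP}. This measure is
$(1+\kappa c)\,dc/\pi\sqrt{1-c^2}$, because the integral of $\log|c'-c|$ against it
equals $-\log2-\kappa c'$ on $[-1,1]$. The shape of the whole array has density
proportional to $\prod(\lambda_k-\lambda_l)^2e^{-\sum\lambda_k}$ \cite{Jo}. Under
$\PP$ it is therefore distributed as $T(1-c_k)/2$, and
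$\EE|\omega|/nT\to\frac12-\frac\kappa4$. Rescaling $\omega$ by $T$ in the integral
for $Z(T)$ gives $\Lambda=(n^2-\EE|\omega|)/T$, and \eqref{Lambda} follows.
\end{proof}

\section{Delocalization of the geodesic}
In this section, we bound the increments of $F_{ij}$. The difficulty lies in the
terms $O_h$, which are sums of order $n$ quantities.

\begin{lemma}\label{overlap}
If $\tilde\nu\in\mathbb R^{r-1}$, $\nu\in\mathbb R^r$, $\tilde\nu\prec\nu$ and
$1\le h\le r-1$, then $O_h(\nu)\ge O_h(\tilde\nu)-1$.
\end{lemma}
\begin{proof}
We first show that $\partial m_a/\partial\nu_b\le0$ for $a\ne b$. By symmetry take
$a=1$ and $b=r$. The polynomial $s_{(L^h)}(e^{\nu_1/L},\dots,e^{\nu_r/L})$ is a sum
over chains $\rho^{(1)}\prec\dots\prec\rho^{(r)}=(L^h)$. These form a distributive
lattice, on which the logarithm of the weight is linear. The exponent
$|\rho^{(1)}|$ of the first variable is increasing, and the exponent
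$Lh-|\rho^{(r-1)}|$ of the last one is decreasing. By the FKG inequality
\cite{FKG}, their covariance is nonpositive. Let $L\to\infty$ and use \eqref{HC}.

Since $\sum_am_a=h$, it follows that $O_h$ decreases in each of its first $h$
variables and increases in each of the others. When one variable $\nu_b$, $b\le h$,
is changed, all $m_a$ with $a\neq b$ move in the same direction, by a total of at
most one. So $O_h$ changes by at most one. By interlacing,
\begin{align*}
O_h(\nu)\ge
O_h(\nu_1,\tilde\nu_1,\dots,\tilde\nu_{h-1},\tilde\nu_{h+1},\dots,\tilde\nu_{r-1},-\infty)
\ge O_h(\tilde\nu,-\infty)-1,
\end{align*}
where the last step replaces $\nu_1$ by $\tilde\nu_h$. As $\nu_r\to-\infty$, the
normalized measure $e^{\nu_r\Pi_{rr}}d\Pi$ concentrates on $\Pi_{rr}=0$ and stays
$U(r-1)$-invariant. It thus converges to the uniform measure on projections in
$\mathbb C^{r-1}$, and $O_h(\tilde\nu,-\infty)=O_h(\tilde\nu)$.
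\end{proof}

\begin{theorem}\label{deloc}
For $v\in\square_\delta$ we have $\EE p_v\le C$ and $\QQ(v\in\Gamma)\le C/n$.
\end{theorem}
\begin{proof}
The two bounds are equivalent by \eqref{palmeq} and \eqref{Lambda}. By
transposition, it suffices to bound the probability $F_{i,j-1}-F_{ij}$ that
$\Gamma$ uses the edge from $v=(i,j)$ to $(i+1,j)$. By \eqref{exact1},
\begin{align}
\Lambda(1-2F_{ij})=\EE[V-V'-O_{n-i}(\nu)+O_i(\nu')].\label{anti}
\end{align}
The terms of $V$ and $V'$ in which both $\lambda_l$ and $\mu_k$ are nonzero cancel.
With $\varphi(\xi)=(T-\xi)^{-1}-T^{-1}$, what remains is
\begin{align*}
V-V'=(j-i)\Big(\sum_l\varphi(\lambda_l)+\sum_k\varphi(\mu_k)+\frac nT\Big).
\end{align*}
Subtract from \eqref{anti} the same identity for $j-1$. The two vectors $\nu$
interlace, the one for $j$ being longer, and the two vectors $\nu'$ interlace in
the opposite order. By Lemma~\ref{overlap}, the terms $O$ contribute at most $2$.
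By interlacing, $\sum\varphi(\lambda_l)$ changes by at most
$\varphi(\lambda_1^{(j)})$, and $\sum\varphi(\mu_k)$ by at most
$\varphi(\mu_1^{(j-1)})$. Using $\lambda_1^{(k)}+\mu_1^{(k)}\le T$, we get
\begin{align}
\Lambda(F_{i,j-1}-F_{ij})\le
C+C\,\EE\bigg[\frac n{\mu_1^{(j)}}+\frac n{\lambda_1^{(j-1)}}\bigg].\label{neg}
\end{align}

Each denominator is the last passage time of a rectangle with $N\ge cn^2$ sites.
The map \eqref{LPP} preserves volume, and a rectangle has at most $\sqrt{N!}$
standard tableaux. So the weights with passage time at most $\epsilon n$ form a set
of volume at most $(\epsilon n)^N/\sqrt{N!}$. On the other hand
$Z(T)\ge e^{-Cn^2}$, since $G\le T$ when all weights are at most $T/2n$. Hence each
denominator is at most $\epsilon n$ with $\PP$-probability at most
$(C\epsilon)^N$, for every $\epsilon>0$. The right side of \eqref{neg} is therefore
bounded.
\end{proof}

\section{Spectral curve and one-point distribution}
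We now take the limit of \eqref{exact2}. We begin by controlling the free points
near $0$ and $T$.

\begin{lemma}\label{walls}
If $d\ge\epsilon n$, then
$\EE\sum_l\{\xi_l^{-2}+(T-\xi_l)^{-2}\}\le C_\epsilon/n$ for large $n$.
\end{lemma}
\begin{proof}
The partial derivatives of $\log\{\cI_{n-i}(\nu)\cI_i(\nu')\}$ in the $\xi_l$ lie
in $[-1,1]$. Put $H=\sum_l\xi_l^{-1}$. Integration by parts in \eqref{density}
along the vector fields $H\sum_l(T-\xi_l)\partial_l$ and
$\sum_l(T/\xi_l-1)\partial_l$ gives, respectively,
\begin{align*}
(d-1)T\,\EE H^2\le Cn^2\,\EE H,\qquad
dT\,\EE\sum_l\xi_l^{-2}\le T\,\EE H^2+Cn\,\EE H.
\end{align*}
The first inequality bounds $\EE H^2$, and the second then bounds
$n\,\EE\sum\xi_l^{-2}$. The same argument applies to $T-\xi_l$.
\end{proof}

Let $i/n\to x$ and $j/n\to y$ with $0<x<y<1$. Decompose $J=2\Pi-1$ according to the
sets $E$ and $E'$, and introduce resolvents for $\Im t>0$:
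\begin{align}
J=\begin{pmatrix}A&B\\B^*&-A'\end{pmatrix},\qquad
\cR=(t-A)^{-1},\qquad\cR'=(t-A')^{-1}.
\end{align}
Apart from $\pm1$, both $A$ and $A'$ have the eigenvalues $2\xi_l/T-1$. Define
\begin{align}
g=\frac1n\sum_{a\in E}\frac{\cR_{aa}}{z-\sigma_a}=\frac{g_+}{z-1}+\frac{g_-}{z+1},
\qquad
g'=\frac1n\sum_{b\in E'}\frac{\cR'_{bb}}{z-\sigma_b}=\frac{g'_+}{z-1}+\frac{g'_-}{z+1}.
\end{align}

\begin{proposition}\label{loop}
Every subsequence has a further subsequence along which $g_\pm$ and $g'_\pm$
converge in probability to deterministic functions of $t$. The limits satisfy
\begin{align}
(t^2-1)(z^2-1)^2(\kappa-g)(\kappa+g')=\cQ_t(z).\label{curve}
\end{align}
\end{proposition}
\begin{proof}
The law \eqref{model} is invariant under $U(n)\times U(n)$. With respect to the
eigenspaces of $\Sigma$, we may therefore write
\begin{align*}
J=\begin{pmatrix}W_1&0\\0&W_2\end{pmatrix}
\begin{pmatrix}\cos\phi&\sin\phi\\\sin\phi&-\cos\phi\end{pmatrix}
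\begin{pmatrix}W_1^*&0\\0&W_2^*\end{pmatrix},
\end{align*}
where $\phi=\mathrm{diag}(\phi_k)$ and the Haar unitaries $W_1,W_2$ are
independent. The functions $g_\pm,g'_\pm$ are bounded and $Cn^{-1/2}$-Lipschitz in
$J$ for the Hilbert--Schmidt norm. By Lemma~\ref{norm}, replacing the $\phi_k$ by
deterministic quantiles changes them by $o(1)$ in probability. Concentration on
the unitary group \cite{AGZ} then shows that their variances tend to zero. Their
expectations are Stieltjes transforms of bounded measures on $[-1,1]$, which gives
the first assertion.

From $J^2=1$ we have $AB=BA'$, $BB^*=1-A^2$ and $B^*B=1-A'^2$. Hence
\begin{align}
\cR BB^*=(1-t^2)\cR+t+A,\qquad B^*\cR B=(1-t^2)\cR'+t+A'.\label{res}
\end{align}
For $a\in E$ and $b\in E'$, let $e_{ab}$ be the matrix unit, and consider the
derivation $\partial J=[e_{ab},J]$. It is a complex combination of infinitesimal
unitary conjugations, so $\int\partial f\,d\Pi=0$ for smooth $f$. We have
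$\partial A=e_{ab}B^*$, $\partial B=-e_{ab}A'-Ae_{ab}$ and
$\partial\Tr J\Sigma=(\sigma_a-\sigma_b)B^*_{ba}$. By \eqref{res},
\begin{align*}
\partial(\cR B)_{ab}=\cR_{aa}(B^*\cR B-A')_{bb}-(\cR A)_{aa}
=(1-t^2)\cR_{aa}\cR'_{bb}+1.
\end{align*}
The weight in \eqref{model} is proportional to $e^{(T/4)\Tr J\Sigma}$, so
\begin{align*}
(t^2-1)\,\EE[\cR_{aa}\cR'_{bb}]
=1+\frac T4(\sigma_a-\sigma_b)\,\EE[(\cR B)_{ab}B^*_{ba}].
\end{align*}
Divide by $n^2(z-\sigma_a)(z-\sigma_b)$ and sum over $a$ and $b$. On the right, the
factor $\sigma_a-\sigma_b$ produces $(z-\sigma_a)^{-1}-(z-\sigma_b)^{-1}$, so one
of the two sums is done by \eqref{res}. By \eqref{Lambda}, the limit is
\begin{align*}
(t^2-1)\{gg'+\kappa(g-g')\}=ee'+\kappa t(e-e')+\frac{\kappa^2}{z^2-1},
\end{align*}
where $e=\frac{1-x}{z-1}+\frac y{z+1}$ and $e'=\frac x{z-1}+\frac{1-y}{z+1}$.
Equivalently,
\begin{align*}
(t^2-1)(\kappa-g)(\kappa+g')
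=\Big(\kappa t-\frac{e-e'}2\Big)^2-\Big(\frac{e+e'}2\Big)^2-\frac{\kappa^2z^2}{z^2-1},
\end{align*}
which is \eqref{curve}.
\end{proof}

\begin{theorem}\label{onepoint}
If $(i/n,j/n)\to(x,y)\in(0,1)^2$, then $F_{ij}\to F(x,y)$. The function $F$ is
locally Lipschitz. For $0<s\le s'<2$,
\begin{align}
\lim_{\delta\to0}\limsup_{n\to\infty}\
\QQ\big(\Gamma\text{ has a site }(a,b)\notin\square_\delta
\text{ with }\lfloor sn\rfloor\le a+b\le\lfloor s'n\rfloor\big)=0.\label{sides}
\end{align}
\end{theorem}
\begin{proof}
Let $x<y$ and take a subsequence as in Proposition~\ref{loop}. Let $z_1,z_2$ be the
roots of $(z^2-1)(\kappa-g)$, and $z_3,z_4$ those of $(z^2-1)(\kappa+g')$. Then
\begin{align}
g_++g_-=\kappa(z_1+z_2),\qquad
g_+-g_-+g'_+-g'_-=\kappa(z_3z_4-z_1z_2).\label{vieta}
\end{align}
For $\Im t>0$, the polynomial $\cQ_t$ has no real root. Indeed, at such a root the
expression in braces in \eqref{quartic} would be real. This forces $z=\pm1$, but
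$\cQ_t(\pm1)<0$. As $t\to\mathrm i\infty$, the four roots behave as
\begin{align*}
z_1\approx1+\frac{1-x}{\kappa t},\quad z_2\approx-1+\frac y{\kappa t},\quad
z_3\approx1-\frac x{\kappa t},\quad z_4\approx-1-\frac{1-y}{\kappa t}.
\end{align*}
Hence $z_1,z_2$ are always the roots in the lower half-plane, and $z_3,z_4$ those
in the upper half-plane. In particular, the limits do not depend on the
subsequence.

The roots remain bounded as $t$ approaches a compact subset of $(-1,1)$. If the
limiting roots are $\zeta,\bar\zeta$ and two real numbers $r_1,r_2$, then
$\{z_1,z_2\}\to\{\bar\zeta,r_1\}$ and $\{z_3,z_4\}\to\{\zeta,r_2\}$ for a suitable
labeling. We apply Stieltjes inversion to \eqref{vieta}. On $(-1,1)$, the measure
$n^{-1}\sum_l\delta_{2\xi_l/T-1}$ converges to the density
\begin{align*}
\varrho(t)=\frac\kappa\pi\,\Im\zeta(t).
\end{align*}
Now weight each point by
$\langle\psi,\Sigma\psi\rangle+\langle\psi',\Sigma\psi'\rangle$, where $\psi,\psi'$
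are the corresponding unit eigenvectors of $A,A'$. The weighted measure converges
to the density $-(r_1+r_2)\varrho$. By Proposition~\ref{matrix}, the conditional
mean of the weight at $\lambda_l$ is $2(M_l+M'_l-1)$.

By Lemma~\ref{walls}, no mass of free points escapes to $\pm1$, and the summands in
\eqref{exact2} are uniformly integrable. The $\lambda_l$ are the $i$ smallest free
points, and so they correspond to the interval $(-1,t_*)$. Therefore
\begin{align*}
\frac{\Lambda F_{ij}}n\to\frac12\int_{-1}^{t_*}
\left(\frac{(x-y)t}{\kappa(1-t^2)}-\frac{r_1+r_2}2-1\right)\varrho\,dt
=\frac12\int_{-1}^{t_*}(\Re\zeta-1)\,\varrho\,dt,
\end{align*}
because the roots of $\cQ_t$ add up to $2(x-y)t/\{\kappa(1-t^2)\}$. With
\eqref{Lambda}, this gives \eqref{defF}. Transposition gives $F_{ji}=1-F_{ij}$.
Theorem~\ref{deloc} then covers the case $x=y$ and shows that $F$ is locally
Lipschitz.

Finally, \eqref{exact2}, Lemma~\ref{walls} and the Cauchy--Schwarz inequality give
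$F(x,y)\le C_\epsilon\sqrt x$ for $y-x\ge\epsilon$. Thus $F(\delta,y)\to0$ as
$\delta\to0$ for every $y>0$. Applying the symmetries of the square to its four
sides, we obtain \eqref{sides}.
\end{proof}

\begin{corollary}\label{cormid}
On the line $x+y=1$, the function $F$ is the distribution function of the density
\eqref{midpoint} in the variable $u=x-y$.
\end{corollary}
\begin{proof}
Take $-\sqrt{1-\kappa^2}<u<0$. Since $\cQ_{-t}(-z)=\cQ_t(z)$, the density $\varrho$
is even. Its mass is $2x$, so we may take $t_*=0$. For $\Re z>0$, put
\begin{align*}
W(z)=\sqrt{1-\kappa^2+\kappa^2z^2},\qquad
\theta(z)=-\frac{z(W(z)+u)}{\kappa(z^2-1)}.
\end{align*}
Every solution of $\theta(z)=t$ is a root of $\cQ_t$. The function $\theta$ is
positive on $(0,1)$ and negative on $(1,\infty)$. It tends to $-\infty$ as
$z\downarrow1$, and to $-1$ from above as $z\to\infty$. So on $(1,\infty)$ it has a
maximum $t_0\in(-1,0)$, attained at some $z_0$.

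For $-1<t<t_0$, all four roots are real. For $t>t_0$, the root $\zeta(t)$ leaves
$z_0$ into the first quadrant, with $\theta(\zeta)=t$. While $t<0$ it cannot return
to the positive axis, where $\theta\notin(t_0,0)$. Nor can it reach the imaginary
axis, where $\theta$ is real only at its zeros $0$ and $\pm\mathrm i\eta$. The zero
at $0$ is simple, so $\zeta(t)\to\mathrm i\eta$ as $t\uparrow0$. We integrate by
parts, and deform the contour to the segments from $z_0$ to $0$ and from $0$ to
$\mathrm i\eta$:
\begin{align*}
\Im\int_{t_0}^0(\zeta-1)^2dt=-2\,\Im\int_{z_0}^{\mathrm i\eta}(z-1)\theta(z)\,dz
=\frac2\kappa\int_0^\eta\frac{w^2}{1+w^2}\,(W(\mathrm iw)+u)\,dw.
\end{align*}
The derivative in $u$ is $(2/\kappa)(\eta-\arctan\eta)$, and the integral vanishes
as $\eta\to0$. Monotonicity and symmetry of $F$ give the remaining values of $u$.
\end{proof}

As a check on the constants, note that $\int\eta\,du=\pi(1-\kappa^2)/2\kappa$ and
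$\int\arctan\eta\,du=\pi(1-\kappa)$. So \eqref{midpoint} has total mass one.

\section{Almost optimal paths and the scaling limit}
It remains to show that $F$ is asymptotically constant along the geodesic. Fix
$0<s<s'<2$, and let $D$ and $D'$ be the antidiagonals $i+j=\lfloor sn\rfloor$ and
$i+j=\lfloor s'n\rfloor$. Fix $R>0$, and call a site $v$ \emph{tight} if
$S_v\le R/\Lambda$. We show that each antidiagonal has about $R$ tight sites,
distributed according to $F$. We then show that the paths through the tight sites
of $D$ reach $D'$ without meeting.

\begin{lemma}\label{regular}
Let $v_1,v_2\in\square_\delta$ be distinct sites on one antidiagonal, and put
$X=(1+p_{v_1})(1+p_{v_2})$. Then $\EE X\le C$. For all $b>0$,
\begin{align}
\EE[X\one(\min(B_{v_1},B_{v_2})\le b)]\le Cb.\label{UI}
\end{align}
\end{lemma}
\begin{proof}
By Lemma~\ref{palm}, the pair $(\omega_{v_1},\omega_{v_2})$ has the density
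\begin{align*}
f(w_1,w_2)=e^{-w_1-w_2}\,\EE[X\one(B_{v_1}>w_1,\ B_{v_2}>w_2)].
\end{align*}
It decreases in both variables, and it is log-concave as a marginal of $\PP$
\cite{BL}. Put $f_0=f(0,0)=\EE X$ and $a_1=\sup\{w:f(w,0)\ge f_0/e\}$, and define
$a_2$ likewise. Then $f\le f_0\exp\{1-\max(w_1/a_1,w_2/a_2)\}$, and integration
gives $f_0a_1a_2\ge c$. On the other hand, Theorem~\ref{deloc} gives
\begin{align*}
f_0a_2/e\le\int_0^\infty f(0,w)\,dw=\EE(1+p_{v_1})\le C,
\end{align*}
and similarly $f_0a_1\le C$. Hence $a_1,a_2\ge c$ and $f_0\le C$. For small $b$,
log-concavity gives $f(b,b)\ge f_0e^{-b/a_1-b/a_2}$. The left side of \eqref{UI} is
at most $f_0-f(b,b)$, which proves the claim.
\end{proof}

\begin{lemma}\label{count}
Let $I=I_n$ be an interval of $D$ or of $D'$, and let $N(I)$ be the number of its
tight sites. Then
\begin{align}
\limsup_{n\to\infty}\EE\left|\frac{N(I)}R-\QQ(\Gamma\text{ meets }I)\right|
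\le R^{-1/2}.
\end{align}
\end{lemma}
\begin{proof}
Say $I\subset D$. By \eqref{slack}, \eqref{palmeq} and \eqref{sides}, the
contribution of $I\setminus\square_\delta$ vanishes as $\delta\to0$. So we may
assume $I\subset\square_\delta$.

The variables $y_v=\sqrt{\omega_v}$ have a density proportional to
$\prod_vy_ve^{-y_v^2}$ on a convex set, because $G$ is convex and increasing in
$\omega$. The Brascamp--Lieb inequality \cite{BL} therefore gives
\begin{align*}
\mathrm{Var}\,\Phi\le2\,\EE\sum_v\omega_v(\partial\Phi/\partial\omega_v)^2.
\end{align*}
Take $\Phi=\sum_{v\in I}\chi(\omega_v)$, where $\chi$ is a smooth probability
density supported in $[0,b]$. Then $\mathrm{Var}\,\Phi\le C_bn$, and the same bound
holds for $\EE[\Phi\mid\mathcal F_D]$. By Lemma~\ref{palm},
\begin{align*}
0\le1+p_v-\EE[\chi(\omega_v)\mid\mathcal F_D]\le(1+p_v)\{b+\one(B_v\le b)\},
\end{align*}
and the right side has mean at most $Cb$ by Lemma~\ref{regular}. Letting
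$n\to\infty$ and then $b\to0$, we find that
$n^{-1}\sum_{v\in I}(p_v-\EE p_v)\to0$ in $L^1$.

Given $\mathcal F_D$, the number $N(I)$ is a sum of independent Bernoulli variables
with the parameters \eqref{slack}, where $\epsilon=R/\Lambda$. By \eqref{UI},
dropping the minimum in \eqref{slack} changes their sum by $O(n\epsilon^2)=o(1)$ in
$L^1$. So by \eqref{palmeq}, the conditional mean of $N(I)$ is
$R\,\QQ(\Gamma\text{ meets }I)+o(1)$ in $L^1$. The conditional variance is at most
the conditional mean, and the lemma follows.
\end{proof}

The \emph{parent} of a site $w$ is the one of its two predecessors $w-(1,0)$ and
$w-(0,1)$ at which $G$ is larger. Iterating gives the \emph{backward path} from
$w$. Let $\mathcal A_\ell(w)$ be the event that the backward paths from the two
predecessors of $w$ do not meet within $\ell$ steps. The following lemma is proved
in Appendix A.

\begin{lemma}\label{coal}
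For each $\delta>0$,
$\displaystyle\lim_{\ell\to\infty}\limsup_{n\to\infty}
n^{-2}\sum_{w\in\square_\delta}\PP(\mathcal A_\ell(w))=0$.
\end{lemma}

\begin{proposition}\label{disjoint}
With $\PP$-probability tending to one, the paths $\Gamma_v$ through the tight sites
$v\in D$ are pairwise disjoint between $D$ and $D'$.
\end{proposition}
\begin{proof}
By \eqref{slack} and \eqref{palmeq}, the probability that one of these paths leaves
$\square_\delta$ between $D$ and $D'$ is at most $R+o(1)$ times the probability in
\eqref{sides}. As $\delta$ is arbitrary, we may discard this event.

Label each site on or beyond $D$ by the point at which its backward path meets
$D$. Distinct paths $\Gamma_v$ start with distinct labels. If two of them meet,
the label must change along one of them, say on the step from $w_1$ to
$w\in\square_\delta$. The parent of $w$ is then its other predecessor $w_2$, and
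$w_1,w_2$ have different labels. The site $w_1$ is tight because it lies on
$\Gamma_v$. The site $w_2$ is tight because $S_{w_2}\le S_w$. Moreover, either $w$
is within $\ell+1$ steps of $D$, or $\mathcal A_\ell(w)$ occurs.

The event $\mathcal A_\ell(w)$ does not depend on the weights on the antidiagonal
through $w_1$ and $w_2$. By Lemma~\ref{palm}, the probability that such a site $w$
exists is therefore at most
\begin{align*}
\frac{CR^2}{n^2}\bigg(\ell n\max_w\EE[p_{w_1}p_{w_2}]
+\sum_{w\in\square_\delta}\EE[p_{w_1}p_{w_2}\one(\mathcal A_\ell(w))]\bigg).
\end{align*}
By Lemma~\ref{regular} and $p_v\le1/B_v$, the maximum is bounded, and each term of
the sum is at most $Cb+b^{-2}\PP(\mathcal A_\ell(w))$. Let $n\to\infty$, then
$\ell\to\infty$ using Lemma~\ref{coal}, and finally $b\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The stated properties of $F$ follow from Theorem~\ref{onepoint}. The function $Z$
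is log-concave \cite{BL}, so $\PP(G\le T-\epsilon n)\le e^{-\epsilon n\Lambda}\to0$.
Thus $\PP$ is, up to a negligible part, a mixture of measures $\QQ$ with parameters
$T'=4\kappa n+o(n)$. Theorem~\ref{onepoint} applies to every such sequence $T'$,
and hence it also gives the one-point distributions under $\PP$.

The rescaled geodesics are uniformly Lipschitz, so their laws are tight. Let
$\gamma$ be a subsequential limit. The continuous function $F$, restricted to the
line $x+y=s$, is the distribution function of $\gamma(s)$. Hence $F(\gamma(s))$ is
uniform on $(0,1)$, and $\gamma(s)=\gamma_{F(\gamma(s))}(s)$ almost surely.

Take points $a$ and $a'$ on the lines $x+y=s$ and $x+y=s'$ with $F(a)>F(a')$. Let
$I\subset D$ and $I'\subset D'$ be the sets of sites to the left of $na$ and $na'$.
Suppose that $\Gamma$ meets $I'$ but not $I$. Suppose also that $I$ has a tight
site, and that the event in Proposition~\ref{disjoint} holds. The site of $\Gamma$
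on $D$ is then tight, since it minimizes $S_v$. The paths $\Gamma_v$ through the
tight sites of $I$ start to the left of $\Gamma$, and they meet neither $\Gamma$
nor each other. They thus reach distinct tight sites of $I'$, and $N(I)\le N(I')$.
The last inequality is also true when $I$ has no tight site. By Lemma~\ref{count}
and Markov's inequality,
\begin{align*}
\limsup_{n\to\infty}\PP(\Gamma\text{ meets }I'\text{ but not }I)
\le\limsup_{n\to\infty}\PP(N(I)\le N(I'))\le\frac{2R^{-1/2}}{F(a)-F(a')}.
\end{align*}
The left side does not depend on $R$, so it vanishes.

Letting $a,a'$ range over countable dense sets, we conclude that
$F(\gamma(s))\le F(\gamma(s'))$ almost surely. The two sides have the same law, so
they are equal. Hence $F(\gamma(s))$ equals one uniform variable $U$ for all
rational $s$. Each $\gamma_\alpha$ is Lipschitz, being a quantile of uniformly
Lipschitz paths. Therefore $\gamma=\gamma_U$.
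\end{proof}

\section{Conclusion}
We have shown that the geodesic in the lower tail converges to a randomly chosen
level curve of the function \eqref{defF}. The Cauchy identity with two cutoffs
gives the function, and the absence of merging among almost optimal paths shows
that the geodesic stays on one level curve. The midpoint density
\eqref{midpoint} tends to the semicircle law as $\kappa\to0$, in agreement with
the result for square tableaux \cite{MaS}. As $\kappa\to1$, its support has width
of order $\sqrt{1-\kappa}$, and its rescaled shape becomes proportional to
$(1-w^2)^{3/2}$.

Our results concern exponential weights on a square, with $\kappa$ fixed. It would
be interesting to let $\kappa$ tend to one with $n$, which should describe the
lower tail of the directed landscape, and to find the fluctuations of the geodesic
around $\gamma_U$. Section 6 uses integrability only through the estimates of
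sections 3--5. This suggests that a single uniform variable also governs the
geodesic for other log-concave weights.

\appendix
\section*{Appendix A}
We prove Lemma~\ref{coal} by adapting the argument of Licea and Newman \cite{LN}.
Choose $w$ uniformly in $\square_\delta$, and consider the field
$G(w+\cdot)-G(w)$. The increments of $G$ along a row or column add up to at most
$T$, so the increments of this field have bounded means. Along any subsequence we
can thus extract a limit $H$ on $\mathbb Z^2$ with stationary, integrable
increments.

By Lemma~\ref{palm} and Theorem~\ref{deloc}, each weight has a conditional density
bounded by $1+p_v$, whose mean is bounded. Hence $H$ is strictly increasing in both
coordinates, and there are no ties in the choice of parents. Given $G$ outside a
finite box, the law of $G$ inside has density proportional to $e^{-|\omega|}$ on
the set of increasing extensions. This kernel is continuous at strictly increasing
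boundary values, so $H$ has the same conditional laws. It suffices to show that
the backward paths of $H$ from $(0,1)$ and $(1,0)$ meet almost surely.

Suppose they do not. The parent relation divides $\mathbb Z^2$ into infinite trees,
and backward paths in different trees do not cross. Apply Poincar\'e recurrence to
the shift by $(1,-1)$. For large $L$, with probability bounded away from zero, the
points $(0,L)$, $(L,0)$ and some point of the antidiagonal between them lie in
three different trees. Following the middle path backward, we may take the third
point to be a site $v$ on the left or bottom side of $[0,L]^2$.

By the ergodic theorem, $H(L,0)/L$ and $H(0,L)/L$ converge to positive limits
$\beta_1$ and $\beta_2$. These are invariant under both shifts, since an increment
at distance $L$ is $o(L)$ in probability. By stationarity and monotonicity,
$H(a,b)=\beta_1a+\beta_2b+o(L)$ in probability, uniformly on $[0,L]^2$. So with
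probability tending to one,
\begin{align}
H(a-1,L)>H(a,0),\qquad H(L,a-1)>H(0,a)\qquad(1\le a<L).\tag{A.1}\label{shield}
\end{align}
Fix $L$ such that \eqref{shield} and the event of three trees occur together with
positive probability. The backward paths from $(0,L)$, $v$ and $(L,0)$, as well as
\eqref{shield}, are determined by $H$ outside $[1,L-1]^2$.

Given these values, there is a positive probability that $H(a,b)$ is as close as we
wish to its minimal value $\max\{H(a,0),H(0,b)\}$ throughout $[1,L-1]^2$. By
\eqref{shield}, the parent of $(a,L)$ is then $(a-1,L)$, and the parent of $(L,a)$
is $(L,a-1)$, for $1\le a<L$. The tree of $v$ now lies strictly between the
backward paths from the adjacent sites $(L-1,L)$ and $(L,L-1)$. So with positive
probability there is an infinite tree on which $a+b$ attains its maximum, at
finitely many sites.

Let each site of such a tree send unit mass to the leftmost of these maximal
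sites. The expected mass sent from the origin is at most one, while the expected
mass received there is infinite. By stationarity these expectations are equal.
This contradiction proves the lemma.

\end{document}
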